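\documentclass[12pt,english,a4paper]{smfart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\let\cal\mathcal
\let\tilde\widetilde
\let\phi\varphi
\let\epsilon\varepsilon
\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\A{{\bf A}}
\def\B{{\bf B}}
\def\O{{\cal O}}
\def\G{{\cal G}}
\def\Zp{{\Z_p}}
\def\Qp{{\Q_p}}
\def\Cp{{{\bf C}_p}}
\def\Qpbar{{\overline{\Q}_p}}
\def\Bdrp{{\B_{\mathrm{dR}}^+}}
\def\Gal{{\mathrm{Gal}}}
\def\End{{\mathrm{End}}}
\def\Fil{{\mathrm{Fil}}}
\def\gr{{\mathrm{gr}}}
\def\sep{{\mathrm{sep}}}
\def\alg{{\mathrm{alg}}}
\def\sh{{\mathrm{sh}}}
\def\g{{\mathfrak g}}
\def\dd{{\mathfrak d}}
\def\h{{\mathfrak h}}
\def\m{{\mathfrak m}}
\def\sltwo{{\mathfrak{sl}_2}}

\title{Lifts of the field of norms without a Frobenius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

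\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and let $K_\infty/K$ be a strictly APF Galois extension. Poyeton proved that if the Galois action on the field of norms lifts to characteristic zero together with a Frobenius of finite height, then $K_\infty$ is a relative Lubin-Tate extension up to a finite extension. What remains if the Frobenius is discarded altogether? We give the complete list of the extensions for which the Galois action alone can be lifted, even if only modulo arbitrarily large powers of $p$, and we show that all of them also have a lift with a Frobenius. We also prove that a lift of finite height exists exactly when $K_\infty$ is abelian over a subfield of $K$ whose degree is the dimension of $\Gal(K_\infty/K)$.
\end{abstract}

\subjclass{11S15; 11S20; 11S31; 11S82; 14L05}
\keywords{Field of norms; $(\phi,\Gamma)$-modules; formal groups; Sen theory; Fargues-Fontaine curve; Lubin-Tate group}

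\maketitle
\tableofcontents

\section*{Introduction}

Let $K$ be a finite extension of $\Qp$ with residue field $k$, and let $K_\infty/K$ be an infinite totally ramified Galois extension which is strictly APF \cite{Win83}. The group $\Gamma=\Gal(K_\infty/K)$ acts on the field of norms $X=k(\!(\pi)\!)$. As in \cite{Ber14,Poy22}, we call this action \emph{liftable} if there are a finite extension $E$ of $\Qp$ whose residue field contains $k$, a power $d$ of $|k|$, and series $P$ and $\{F_g\}_{g\in\Gamma}$ in the $p$-adic completion $\O_E\{\!\{T\}\!\}$ of $\O_E[\![T]\!][1/T]$ such that
\begin{gather}
\overline F_g(\pi)=g(\pi),\qquad F_g\circ F_{g'}=F_{g'g}, \label{action}\\
\overline P=T^d,\qquad F_g\circ P=P\circ F_g. \label{frobenius}
\end{gather}
The lift is \emph{of finite height} if $P\in\O_E[\![T]\!]$. In that case $\Gamma$ is abelian by a theorem of Berger \cite{Ber14}. The main theorem of Poyeton \cite[Thm. 0.1]{Poy22}, which builds on \cite{Ber16}, then says that a finite extension of $K_\infty$ is generated over a $p$-adic field by the torsion points of a relative Lubin-Tate group. Two examples outside the finite height case have been settled recently, for odd $p$. Wei \cite{Wei26} has lifted the anticyclotomic $\Zp$-extension of $\Q_{p^2}$, and Yuan \cite{Yua26} has shown that $\Qp(\mu_{p^\infty},p^{1/p^\infty})/\Qp$ is not liftable.

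The obstructions found in these articles all come from the series $P$. Here we remove the finite height hypothesis from Poyeton's theorem, and we remove $P$ as well. Let $S$ be a finite local ring whose residue field contains $k$. A \emph{lift of the action over $S$} is a family of series $F_g\in S(\!(T)\!)$ satisfying \eqref{action}. No continuity in $g$ is required.

Two families of Galois representations appear in the answer. Let $F\subset\Qpbar$ be a finite extension of $\Qp$ and let $L/F$ be finite. A character $\chi:\G_L\to(F,+)$ is \emph{$F$-analytic} if $\sigma\circ\chi$ has Sen weight $0$ for every embedding $\sigma:F\to\Qpbar$ other than the inclusion. The logarithm of a Lubin-Tate character of $F$ is an example.

Next let $F_0\subset\Qpbar$ be finite over $\Qp$ and let $z\in\Qpbar$ have degree $3$ over $F_0$. Let $\mathfrak b_z\subset\sltwo(\Qpbar)$ be the stabilizer of $z\in{\bf P}^1$, with nilradical $\mathfrak n_z$. We filter $\sltwo(F_0)\otimes_\Qp\Qpbar=\prod_{\sigma:F_0\to\Qpbar}\sltwo(\Qpbar)$, with jumps $-1,0,1$, by
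$$\Fil^1=\mathfrak n_z\times 0,\qquad \Fil^0=\mathfrak b_z\times\prod_{\sigma\ne\mathrm{id}}\sltwo(\Qpbar).$$
With $\B_e=\B_{\mathrm{cris}}^{\phi=1}$, we set $V_z=\Fil^0(\sltwo(F_0)\otimes_\Qp\B_e)$. This is a Lie algebra over $\Qp$ on which $\G_{F_0(z)}$ acts.

Our main result is the following.

\begin{theo}\label{main}
The group $\Gamma$ is a $p$-adic Lie group. Let $\g$ be its Lie algebra and $h$ its dimension. The following are equivalent:
\begin{enumerate}
\item for every $N$, the action of $\Gamma$ has a lift over some finite local ring in which $p^N\neq0$;
\item the action of $\Gamma$ is liftable;
\item there is a field $F\subset K^{\mathrm{unr}}$ of degree $h$ over $\Qp$ such that one of the following holds:
\begin{enumerate}
\item[(a)] an open subgroup of $\Gamma$ is identified with an open subgroup of $(F,+)$ by an $F$-analytic character;
\item[(b)] $F=F_0(z)$ with $z$ cubic over $F_0$, and $\g\simeq V_z$ as Lie algebras with an action of an open subgroup of $\G_K$.
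\end{enumerate}
\end{enumerate}
Case (b) occurs for every pair $(F_0,z)$.
\end{theo}

In particular, if the action alone lifts to characteristic zero, then $\g$ is abelian or is a form of $\sltwo$ over a $p$-adic field. This excludes the false Tate curve extension of any $K$, as Yuan expected, and it does so even without a Frobenius.

For lifts of finite height, we replace the conclusion of \cite[Thm. 0.1]{Poy22}, which holds up to a finite extension and has no converse, by a necessary and sufficient condition.

\begin{theo}\label{finite height}
The action of $\Gamma$ has a lift of finite height if and only if $K_\infty$ is abelian over a subfield $F$ of $K$ with $[F:\Qp]=\dim\Gamma$.
\end{theo}

These fields $K_\infty$ are exactly the invariants of a relative Lubin-Tate extension under a finite subgroup of $\O_F^\times$, whose order may be divisible by $p$. This answers the question on base change asked in the introduction of \cite{Poy22} (corollary \ref{base change}).

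Theorem \ref{main} does not say that a given lift of the action commutes with a Frobenius, only that some lift does. We also do not decide when the action alone lifts to $\O_E[\![T]\!]$: for that problem we only prove that (3) is necessary.

The main step is \S\ref{sec formal}, where an interpolation argument shows that the multiplication of $\Gamma$ is described near $1$ by a formal group law of height $h$, in any lift of the action. Reading a group structure from the powers $\gamma^{p^n}$ is in the spirit of Chai's rigidity theorem \cite{Cha08}. In \S\ref{sec lifts} we build lifts from this formal group, in a way modelled on the description of Igusa varieties in \cite{How20}. In \S\ref{sec periods} we express it through the Sen operator, as a modification of a trivial bundle on the Fargues-Fontaine curve of the kind used in \cite{SW13}. Theorem \ref{main} is proved in \S\ref{sec list}. Theorem \ref{finite height} is proved in \S\ref{sec height}, which does not depend on \S\S\ref{sec formal}--\ref{sec list}.

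\section{Lifting the field of norms}

In this section, we collect the estimates satisfied by a lift of the action. The letters $c$ and $C$ denote positive constants which may change from line to line, and which never depend on the integers $n$ and $m$.

We embed $X$ and its separable closure $X^\sep$ in the tilt $\Cp^\flat$, equivariantly for $\G_K$, so that $H_K=\Gal(\Qpbar/K_\infty)$ is the Galois group of $X^\sep/X$ \cite{Win83}. Let $I\subset\G_K$ be the inertia group. Replacing $K$ by a finite unramified extension changes neither $\Gamma$, nor $\pi$, nor the conditions of theorem \ref{main}, and we do so when convenient.

\begin{prop}
The group $\Gamma$ is a $p$-adic Lie group.
\end{prop}

\begin{proof}
Let $e=v_K(p)$ and let $\psi$ be the Herbrand function of $K_\infty/K$. Being strictly APF means that $\psi(u)\ge c[\Gamma:\Gamma^u]$ for $u\ge1$. As $\psi'(u)=[\Gamma:\Gamma^u]$, this gives $\psi(u+2e)\le C\psi(u)$.

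Let $L$ be the fixed field of the pro-$p$ group $\Gamma^u$. We have $\psi_{L/K}(u')=\psi(u)+(u'-u)[L:K]$ for $u'\ge u$. A cyclic extension of $L$ of degree $p$ inside $K_\infty$ has its ramification break between $\psi(u)$ and $2e[L:K]$. Hence $\psi(u)\le2e[\Gamma:\Gamma^u]$, and every such extension is fixed by $\Gamma^{u+2e}$. The first fact shows that $[\Gamma^u:\Gamma^{u+2e}]$ is bounded, and the second that $\Gamma^{u+2e}$ lies in the Frattini subgroup of $\Gamma^u$. The open normal subgroups $\Gamma^u$ thus have a bounded number of generators. By a result of Lubotzky and Mann \cite[Prop. 3.9]{DDMS}, $\Gamma^u$ is powerful for large $u$, hence analytic.
\end{proof}

Fix a normal open uniform subgroup $\Gamma_0=\exp(\Lambda)$, where $\Lambda\subset\g$ is a lattice, and let $\Gamma_n=\exp(p^n\Lambda)$. We have $[\Gamma_m,\Gamma_n]\subset\Gamma_{m+n}$. By Sen's theorem \cite{Sen72}, $\Gamma^{ne+C}\subset\Gamma_n\subset\Gamma^{ne-C}$. Since the ramification groups of the action on $X$ are those of $K_\infty/K$ in the lower numbering \cite[\S3.3]{Win83}, we get
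\begin{equation}\label{sen}
cp^{hn}\le v_X(\gamma\pi-\pi)\le Cp^{hn}\qquad\text{for }\gamma\in\Gamma_n\setminus\Gamma_{n+1}.
\end{equation}

Now fix a lift of the action over a finite local ring $S$, whose maximal ideal $\m$ satisfies $\m^\ell=0$. The case $S=k$ is allowed. The group $\Gamma$ acts on $A=S(\!(T)\!)$ by $g(f)=f\circ F_g$, and we put
$$a_\gamma=\gamma(T)-T.$$
For $f\in A$, let $v(f)$ be the largest $r$ such that $f\in T^rS[\![T]\!]$, and let $\overline v(f)$ be the valuation of $f$ modulo $\m$. We have $v(ff')\ge v(f)+v(f')$.

\begin{lemm}\label{products}
If $x_1,\dots,x_r\in S[\![T]\!]$ satisfy $\overline v(x_i)\le N$, then $v\big((\prod x_i)^{\pm1}\big)\ge\pm\sum\overline v(x_i)-\ell N$.
\end{lemm}

\begin{proof}
Write $x_i=T^{\overline v(x_i)}u_i(1+\epsilon_i)$ with $u_i\in S[\![T]\!]^\times$ and $\epsilon_i\in T^{-N}\m[\![T]\!]$. The $(1+\epsilon_i)^{\pm1}$ lie in the ring $S[\![T]\!][T^{-N}\m]$, which is contained in $T^{-\ell N}S[\![T]\!]$.
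\end{proof}

The same argument, applied to the powers of $F_g$, shows that each $g\in\Gamma$ changes $v$ by a bounded amount.

\begin{lemm}\label{estimate}
For $n$ large and $\gamma\in\Gamma_n$, we have $v(a_\gamma)\ge cp^{hn}$. In particular $\gamma$ preserves $v$.
\end{lemm}

\begin{proof}
We first show by induction on the length of $S$ that $F_\gamma\in TS[\![T]\!]$ for $\gamma$ near $1$. Suppose that this holds on $\Gamma_n$ modulo a minimal ideal $\mathfrak a\simeq S/\m$. Write $F_\gamma=F_\gamma^++b_\gamma$ with $F_\gamma^+\in TS[\![T]\!]$ and $b_\gamma\in\mathfrak a(\!(T)\!)$. By the chain rule, $\beta_\gamma=(b_\gamma/\overline F_\gamma')\,\partial_T$ is a cocycle with values in $\mathfrak a(\!(T)\!)\partial_T/T\mathfrak a[\![T]\!]\partial_T$, a discrete module killed by $p$.

Given $\gamma$, we have $\beta_{\gamma^{p^m}}=(\gamma-1)^{p^m-1}\beta_\gamma=0$ for some $m$. Let $Z$ be the closed subgroup generated by $\gamma^{p^m}$. For $\delta\in Z$ we have $(\gamma^{p^m}-1)\beta_\delta=(\delta-1)\beta_{\gamma^{p^m}}=0$. So $\beta$ is a homomorphism on $Z$, and it vanishes on $Z^p$. Applying this to a basis of the uniform group $\Gamma_n$, we find that $\beta$ vanishes on an open subgroup, which ends the induction.

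Now let $\gamma\in\Gamma_n$ with $n$ large. By \eqref{sen}, $a_\gamma\in TJ$, where $J=(\m,T^N)\subset S[\![T]\!]$ and $N\ge cp^{hn}$. If $a_\gamma\in TJ^r$, then $\gamma-1$ sends $TJ^s$ to $TJ^{s+r}$ for all $s\geq 0$, and since $p\in J$ we get $a_{\gamma^p}\in TJ^{r+1}$. Hence $a_\gamma\in TJ^\ell\subset T^NS[\![T]\!]$ for $\gamma\in\Gamma_{n+\ell}$.
\end{proof}

\section{The formal group of a lift}\label{sec formal}

In this section, we attach a formal group to the lift fixed above and deduce an obstruction to lifting. If $f$ is a power series, $f_{<R}$ denotes its part of total degree less than $R$.

\begin{defi}
Let $\Phi$ be an $A$-valued function defined near $1$ in $\Gamma^r$, and let $f\in A[\![a_1,\dots,a_r]\!]$. We say that $f$ is an \emph{expansion} of $\Phi$, and write $\Phi\sim f(a_{\gamma_1},\dots,a_{\gamma_r})$, if for every $N$, every $R$ large in terms of $N$, and every $n$ large in terms of $N$ and $R$,
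$$v\big(\Phi(\gamma_1,\dots,\gamma_r)-f_{<R}(a_{\gamma_1},\dots,a_{\gamma_r})\big)\ge Np^{hn}\qquad\text{for all }\gamma_i\in\Gamma_n.$$
\end{defi}

No convergence of $f$ is required. By lemma \ref{estimate}, expansions can be added, multiplied, and substituted in one another when the inner one has no constant term. Let $\cal T:A\to A[\![a]\!]$ be the Taylor map $f\mapsto f(T+a)$. Then $\gamma(f)\sim\cal T(f)(a_\gamma)$ for $f\in A$.

We use divided differences. For $f=\sum f_sb^s$ and nodes $b_0,\dots,b_j$ with invertible differences,
\begin{equation}\label{divided}
\sum_i\frac{f(b_i)}{\prod_{l\ne i}(b_i-b_l)}=f_j+\sum_{s>j}f_s\,\mathrm h_{s-j}(b_0,\dots,b_j),
\end{equation}
where the $\mathrm h_s$ are the complete symmetric polynomials. Fix $\delta\in\Gamma_0\setminus\Gamma_1$, and put $\delta_{m,i}=\delta^{ip^m}$ and $b_{m,i}=a_{\delta_{m,i}}$ for $0\le i\le j$. These nodes satisfy $v(b_{m,i})\ge cp^{hm}$. By \eqref{sen} and lemma \ref{products}, the inverses of the denominators in \eqref{divided} have $v\ge-C_jp^{hm}$.

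\begin{lemm}\label{unique}
A function has at most one expansion.
\end{lemm}

\begin{proof}
Suppose that $0\sim f$, and fix a multi-index $\underline j$. Apply \eqref{divided} to $f_{<R}$ in each variable, with the nodes $b_{n,i}$. The left side has $v\ge(N-C_{\underline j})p^{hn}$, and the right side tends to $f_{\underline j}$ as $n\to\infty$. Taking $N>C_{\underline j}$ gives $f_{\underline j}=0$.
\end{proof}

The next lemma uses that the growth $p^{hn}$ in \eqref{sen} is also that of the index of $\Gamma_n$. This is what produces the factor $n$.

\begin{lemm}\label{interpolation}
Fix $r\ge0$ and a large $n_0$. There are constants $c,C$ with the following property. If $f=\sum f_sa^s\in T^{-M}S[\![T,a]\!]$ satisfies $v(f(a_\gamma))\ge M'$ for all $\gamma\in\Gamma_{n_0}$, then for all $n\ge n_0$,
$$v(f_r)\ge\min(M',\,cnp^{hn}-M)-Cp^{hn}.$$
\end{lemm}

\begin{proof}
Let $U$ be the subgroup of the $\gamma\in\Gamma_{n_0}$ with $\overline v(a_\gamma)\ge p^{hn}$, and let $Z\ni1$ be a set of representatives of $\Gamma_{n_0}/U$. For $\gamma\ne\gamma'$ in $Z$, the number $\overline v(a_\gamma-a_{\gamma'})=\overline v(a_{\gamma^{-1}\gamma'})$ is less than $p^{hn}$ and depends only on $\gamma^{-1}\gamma'U$. So $D=\sum_{\gamma'\ne\gamma}\overline v(a_\gamma-a_{\gamma'})$ does not depend on $\gamma$. For $n_0\le m\le n-C$, the set $\Gamma_m\setminus\Gamma_{m+1}$ contains at least $cp^{h(n-m)}$ elements of $Z$, each with $\overline v(a_\gamma)\ge cp^{hm}$, by \eqref{sen}. Therefore $D\ge(cn-C)p^{hn}$.

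Let $Q(a)=\prod_{\gamma\in Z}(a-a_\gamma)$. Weierstrass division and Lagrange's formula give
$$f=Qf^*+\sum_{\gamma\in Z}f(a_\gamma)\prod_{\gamma'\ne\gamma}\frac{a-a_{\gamma'}}{a_\gamma-a_{\gamma'}},\qquad f^*\in T^{-M}S[\![T,a]\!].$$
A coefficient of degree at most $r$ of $Q$, or of $Q/(a-a_\gamma)$, is up to sign a sum of products of all but at most $r+1$ of the nonzero $a_{\gamma'}$. By lemma \ref{products} it has $v\ge D-(r+1+\ell)p^{hn}$, while the inverse of each denominator has $v\ge-D-\ell p^{hn}$. The lemma follows.
\end{proof}

\begin{prop}\label{existence}
For each $j$, the coefficient $\Phi_j(\gamma)$ of $b^j$ in $F_\gamma(T+b)$ has an expansion.
\end{prop}

\begin{proof}
For $m$ large, let
$$L_m(a)=\sum_{i=0}^j\frac{F_{\delta_{m,i}}(T+a)}{\prod_{l\ne i}(b_{m,i}-b_{m,l})}.$$
Its coefficients have $v\ge-C_jp^{hm}$. Let $\gamma\in\Gamma_{n_0}$. The numerator $F_{\delta_{m,i}}(T+a_\gamma)=\gamma\delta_{m,i}(T)$ differs from $\delta_{m,i}\gamma(T)=F_\gamma(T+b_{m,i})$ by a term with $v\ge cp^{h(m+n_0)}$, because $[\Gamma_m,\Gamma_{n_0}]\subset\Gamma_{m+n_0}$. We fix $n_0$ so large that $cp^{hn_0}\ge C_j+1$. Formula \eqref{divided} for $F_\gamma(T+b)$ then gives
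\begin{equation}\label{approx}
v\big(L_m(a_\gamma)-\Phi_j(\gamma)\big)\ge c_0p^{hm}\qquad\text{for all }\gamma\in\Gamma_{n_0},
\end{equation}
with $c_0>0$ independent of $m$.

Fix $r$, and apply lemma \ref{interpolation} to $L_{m+1}-L_m$ with $M=O(p^{hm})$, $M'=c_0p^{hm}$ and $n=m-m_1$. Here $m_1$ is a constant chosen so that $Cp^{-hm_1}\le c_0/2$. For $m$ large the minimum in the lemma is $M'$, so the $r$-th coefficient of $L_{m+1}-L_m$ has $v\ge c_0p^{hm}/2$. Thus $L_m$ converges coefficientwise to some $f\in A[\![a]\!]$, and each coefficient of $L_m-f$ has $v\ge c_0p^{hm}/2$ for $m$ large.

Given $N$, choose $m_2$ with $c_0p^{hm_2}/2\ge N$. Let $\gamma\in\Gamma_n$ and $m=n+m_2$. The terms of degree at least $R$ of $L_m(a_\gamma)$ have $v\ge(Rc-C_jp^{hm_2})p^{hn}$, which is at least $Np^{hn}$ for $R$ large. The other terms agree with $f_{<R}(a_\gamma)$ to the same precision once $n$ is large. By \eqref{approx}, $\Phi_j\sim f$.
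\end{proof}

For $g\in\Gamma$, put $j_g(b)=F_g(T+b)-F_g(T)$. Ring homomorphisms are applied to power series coefficientwise.

\begin{theo}\label{group}
There is a unique series $G\in A[\![a,b]\!]$ such that $a_{\gamma\gamma'}\sim G(a_\gamma,a_{\gamma'})$. It is a commutative formal group law, its formation commutes with change of $S$, and:
\begin{enumerate}
\item its reduction modulo $\m$ has height $h$;
\item for $g\in\Gamma$, $j_g$ is an isomorphism $G\to g(G)$;
\item $b\mapsto G(a,b)-a$ is an isomorphism $G\to\cal T(G)$ over $A[\![a]\!]$.
\end{enumerate}
\end{theo}

\begin{proof}
By proposition \ref{existence} there is a series $G$ with $F_\gamma(T+b)-T\sim G(a_\gamma,b)$, coefficientwise in $b$. Since $F_\gamma(T+b)\in S[\![T,b]\!]$, we can set $b=a_{\gamma'}$ and obtain $a_{\gamma'\gamma}\sim G(a_\gamma,a_{\gamma'})$. We have $a_{\gamma\gamma'}-a_{\gamma'\gamma}\sim0$, because $[\Gamma_n,\Gamma_n]\subset\Gamma_{2n}$. The first assertions now follow from lemma \ref{unique} and the group axioms of $\Gamma$.

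For (1) we can take $S=k$. As $a_{\gamma^p}\sim[p](a_\gamma)$, the upper bound in \eqref{sen} shows that $[p]\ne0$. If $G$ has height $h'$, then $v(a_{\gamma^p})-p^{h'}v(a_\gamma)$ is constant for $\gamma\neq1$ near $1$. Iterating and comparing with \eqref{sen} gives $h'=h$.

We have $g(a_{g^{-1}\gamma g})=\gamma(F_g)-F_g\sim j_g(a_\gamma)$. Applying $g$ to the expansion of $a_{g^{-1}\gamma\gamma'g}$ therefore gives (2). Finally, write (2) for $g=\gamma$ near $1$ and take expansions of the coefficients. Since $j_\gamma(b)\sim G(a_\gamma,b)-a_\gamma$ and $\gamma(G)\sim\cal T(G)(a_\gamma)$, we get (3).
\end{proof}

From now on, until the end of \S\ref{sec list}, we assume that $k\supset{\bf F}_{p^h}$. We write $\overline G$ for the group over $X$ obtained with $S=k$. Let $\tilde G_0$ be the formal group over $\Zp$ with logarithm $\log_0(y)=\sum_{i\ge0}p^{-i}y^{p^{hi}}$. Its reduction $G_0$ satisfies $[p](y)=y^{p^h}$. The endomorphisms of $G_0$ are defined over $k$ and form the maximal order $\O_D$ of a central division algebra $D$ of dimension $h^2$ over $\Qp$. By Lazard's theorem \cite{Laz55} there is an isomorphism $\iota:G_0\to\overline G$ over $X^\sep$. Since $j_{gg'}=g(j_{g'})\circ j_g$, the formula
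\begin{equation}\label{rho}
g(\iota)=j_g\circ\iota\circ\rho(g)
\end{equation}
defines a continuous homomorphism $\rho:\G_K\to\O_D^\times$.

\begin{prop}\label{obstruction}
If $\rho(I)$ is not commutative, there is an $N$ such that $p^N=0$ in every finite local ring over which the action has a lift.
\end{prop}

\begin{proof}
Let $\cal R=W(\overline k)[\![u_1,\dots,u_{h-1}]\!]$ be the deformation ring of $G_0$ \cite{LT66}. It also classifies deformations over local Artinian $W(\overline k)$-algebras with larger residue fields, and $\O_D^\times$ acts on it continuously. Let $\cal J\subset \cal R$ be the ideal of the fixed locus of $\rho(I)$. Suppose that $p$ is not nilpotent in $\cal R/\cal J$. Then $\rho(I)$ lifts to automorphisms of a one-dimensional formal group over a domain of characteristic zero, so it is commutative. Hence $p^N\in\cal J$ for some $N$.

Take a lift over $S$, and let $A^\sh$ be the strict henselization of the Artinian ring $A$, with residue field $X^\sep$. It is flat over the strict henselization $S^\sh$ of $S$, and $I$ acts on it $S^\sh$-linearly. The pair $(G,\iota)$ is classified by a map $u:\cal R\to A^\sh$. By theorem \ref{group} (2) and \eqref{rho}, $g\circ u=u\circ\rho(g)^*$ for $g\in I$.

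As $u$ kills a power of the maximal ideal, its image is fixed by an open subgroup $I'$ of $I$. We have $(X^\sep)^{I'}=\overline k$, because a local field of characteristic $p$ has only finitely many automorphisms fixing a given nonconstant element. By induction on the length of $S$, $(A^\sh)^{I'}=S^\sh$. So the image of $u$ is fixed by all of $I$, which means that $u$ kills $\cal J$.
\end{proof}

\section{From formal groups to lifts}\label{sec lifts}

In this section, we go in the opposite direction and construct lifts from lifts of $\overline G$.

Let $\O$ be the ring of integers of a $p$-adic field, with uniformizer $\varpi$ and residue field $k_\O\subset k$. Let $\cal F$ be a formal group over $\O$ with an endomorphism $f\equiv y^Q$ modulo $\varpi$, where $Q$ is a power of $|k_\O|$. Suppose given an isomorphism $\iota:\overline{\cal F}\to\overline G$ over $X^\sep$, and define automorphisms $\rho_\iota(g)$ of $\overline{\cal F}$ by \eqref{rho}. The Taylor map extends uniquely to $X^\sep$, and we define
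$$\Delta:X^\sep\to X^\sep[\![y]\!],\qquad\Delta(x)=\cal T(x)(\iota(y)).$$

\begin{lemm}\label{coaction}
The map $\Delta$ is an action of $\overline{\cal F}$ on $X^\sep$. For $g\in\G_K$, it satisfies $\Delta(gx)=g(\Delta x)\circ\rho_\iota(g)^{-1}$.
\end{lemm}

\begin{proof}
By theorem \ref{group} (3), $\cal T(\iota)$ and $\overline G(a,\iota(\cdot))-a$ are two isomorphisms $\overline{\cal F}\to\cal T(\overline G)$ over $X^\sep[\![a]\!]$. They agree modulo $a$, so they are equal by rigidity in finite height. Setting $a=\iota(y)$ gives $\iota(y)+\Delta(\iota)(y')=\iota(\overline{\cal F}(y,y'))$, which is the associativity of $\Delta$. The last formula follows from $\cal T(gx)=g(\cal Tx)\circ j_g$ and \eqref{rho}.
\end{proof}

Let $X^\alg$ be the perfect closure of $X^\sep$ and let $W_\O(X^\alg)$ be its ring of ramified Witt vectors.

\begin{prop}\label{canonical}
There is a complete discrete valuation ring $\A\subset W_\O(X^\alg)$, with uniformizer $\varpi$ and residue field $X^\sep$, to which $\Delta$ lifts as an action $\A\to\A[\![y]\!]$ of $\cal F$. It is stable under the Frobenius $\phi_Q$, and under every $g\in\G_K$ such that $\rho_\iota(g)$ lifts to an automorphism of $\cal F$.
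\end{prop}

\begin{proof}
Let $\cal F_m=\varprojlim_n\cal F[f^{m+n}]$, with transition maps $f$. This is a flat affine group scheme over $\O$, the ring of its special fiber is $k_\O[y^{1/p^\infty}]/(y^{Q^m})$, and $\cal F_m/\cal F_0=\cal F[f^m]$. Taking $Q^n$-th roots in $\Delta$ gives an action of $\overline{\cal F}_m$ on $X^\alg$. Since $\Delta(\pi)-\pi$ is $y$ times a unit, the action of $\overline{\cal F}_0$ identifies $X^\alg\otimes_{X^\sep}X^\alg$ with $X^\alg\otimes\O(\overline{\cal F}_0)$. By faithfully flat descent, the cochain complex $X^\alg\otimes\O(\overline{\cal F}_0)^{\otimes\bullet}$ is a resolution of $X^\sep$.

Let $W_r=W_\O(X^\alg)/\varpi^r$. As $X^\alg$ is perfect, $\O$-algebra maps from $W_r$ to an $\O/\varpi^r$-algebra correspond bijectively to their reductions modulo $\varpi$. The action above therefore lifts uniquely to an action of $\cal F_m$ on $W_r$. The complex $W_r\otimes\O(\cal F_0)^{\otimes\bullet}$ is flat over $\O/\varpi^r$ and reduces to a resolution of $X^\sep$. So the ring $\A_r$ of $\cal F_0$-invariants is flat over $\O/\varpi^r$, with $\A_{r+1}/\varpi^r=\A_r$ and $\A_1=X^\sep$. We let $\A=\varprojlim\A_r$. The groups $\cal F[f^m]$ act on $\A_r$, and these actions define that of $\cal F$.

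Modulo $\varpi$, the maps $\phi_Q$ and $g$ commute with the action up to the endomorphisms $f$ and $\rho_\iota(g)^{-1}$ of $\overline{\cal F}_0$. When these endomorphisms lift, the same holds on $W_r$ by uniqueness of lifts, and so $\A_r$ is preserved.
\end{proof}

A uniformizer of a finite separable extension of $X$ is a $p$-basis of it. Recall that a homomorphism from a Cohen ring to a complete local ring is uniquely specified by a map of residue fields and by compatible images of a lifted $p$-basis.

\begin{coro}\label{CM lifts}
If $\rho(\G_K)$ is contained in a subfield $F$ of $D$ of degree $h$, then the action of $\Gamma$ is liftable.
\end{coro}

\begin{proof}
The group $G_0$ is a formal $\O_F$-module of $\O_F$-height one, where $\O_F\to k$ is given by the action on the tangent space. Over $\overline k$ it is thus $\O_F$-linearly isomorphic to the reduction of a Lubin-Tate group $\cal F$ over $\O=\O_F$. We take $f=[\varpi]$ and compose $\iota$ with this isomorphism. Every $\rho_\iota(g)$ is then $\O_F$-linear, so it lies in $\O_F^\times$ and lifts to $\cal F$.

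By proposition \ref{canonical} and Hilbert's theorem 90, $\A^{H_K}$ is a complete discrete valuation ring with uniformizer $\varpi$ and residue field $X$. It carries commuting actions of $\Gamma$ and of $\phi_{|k|}$, which are linear over $\O_E=W_\O(k)$. A lift $T$ of $\pi$ identifies it with $\O_E\{\!\{T\}\!\}$ in such a way that these maps are substitutions.
\end{proof}

\begin{coro}\label{primitive}
Take $\cal F=\tilde G_0$ and $f=[p]$. Let $T\in\A$ lift a uniformizer of a finite separable extension of $X$, let $Y(a)\in\A[\![a]\!]$ be the inverse series of $\Delta(T)-T$, and let $w=Y'(0)$. Then $\frac{d}{da}\log_0Y(a)=w(T+a)$.
\end{coro}

\begin{proof}
The map $\Delta$ is the Taylor map in $T$, evaluated at $a=\Delta(T)-T$. Its associativity reads $\log_0Y(a+b)=\log_0Y(a)+\log_0\big(\cal T(Y)(b)\big)$. We differentiate in $b$ at $b=0$.
\end{proof}

\section{Periods and the Sen operator}\label{sec periods}

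In this section, we relate $\rho$ to the arithmetic of $K_\infty/K$. By Sen's theory \cite{Sen80}, there is a nonzero $\G_K$-invariant element $\Theta\in\g\otimes\Cp$ which induces the Sen operator of every representation of an open subgroup of $\Gamma$. We normalize it so that $\Qp(1)$ has weight $1$.

We use the following facts from \cite{FF18}. Let $\cal X$ be the Fargues-Fontaine curve of $\Cp^\flat$. Its point $\infty$ has completed local ring $\Bdrp$, with uniformizer $t$, and its complement is $\mathrm{Spec}\,\B_e$. No other closed point has a finite orbit under $I$. Semistable bundles of slope $0$ are trivial, and $\O(1/h)$ is the unique stable bundle of rank $h$ and degree $1$. If $\m^\flat$ is the maximal ideal of $\O_{\Cp^\flat}$, the map
$$\cal L:G_0(\m^\flat)\to H^0(\cal X,\O(1/h))=(\B_{\mathrm{cris}}^+)^{\phi^h=p},\qquad\cal L(y)=\sum_{i\in\Z}p^{-i}[y^{p^{hi}}],$$
is an isomorphism, and it identifies $D$ with $\End(\O(1/h))$. The value of a section $x$ at $\infty$ is $(\theta\phi^{-j}x)_{0\le j<h}$.

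We write $\cal E$ for $\O(1/h)$ with $g\in\G_K$ acting by $\rho(g)\circ g$. We extend $v$ from $X$ to $\Cp^\flat$, and put $\overline Y=\iota^{-1}:\overline G\to G_0$.

\begin{lemm}\label{kappa}
There is an injective $\G_K$-equivariant linear map $\kappa:\g\to G_0(\m^\flat)=H^0(\cal X,\cal E)$ such that, for every $N$, for $R$ large and then $n$ large,
$$v\big(\overline Y_{<R}(a_\gamma)-\kappa(\log\gamma)\big)\ge Np^{hn}\qquad\text{for all }\gamma\in\Gamma_n.$$
\end{lemm}

\begin{proof}
For $\xi\in\Lambda$, let $\kappa_{R,n}(\xi)=\overline Y_{<R}(a_{\exp p^n\xi})^{p^{-hn}}$. We have $a_{\gamma^p}\sim[p](a_\gamma)$ and $\overline Y\circ[p]=\overline Y^{p^h}$. So, given $N$, the class of $\kappa_{R,n}(\xi)$ modulo elements of valuation at least $N$ is independent of $R$ and $n$, for $R$ large and then $n$ large, uniformly in $\xi$. These classes define $\kappa(\xi)$, and $\kappa(p\xi)=[p]\kappa(\xi)$. By \eqref{sen}, $c\le v(\kappa(\xi))\le C$ on $\Lambda\setminus p\Lambda$. The map $\kappa$ is additive by theorem \ref{group}, because $\exp(p^n\xi)\exp(p^n\xi')\equiv\exp p^n(\xi+\xi')$ modulo $\Gamma_{2n}$. Hence it extends to an injective $\Qp$-linear map. Finally $g(a_\gamma)\sim j_g(a_{g\gamma g^{-1}})$ and \eqref{rho} give $\kappa(\mathrm{Ad}(g)\xi)=\rho(g)g(\kappa(\xi))$.
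\end{proof}

We now describe $\Theta$ by approximate coboundaries. Let $\Gamma'$ be the image of $I$ in $\Gamma\times\Zp^\times$, the second map being the cyclotomic character. Let $\g'$ be its Lie algebra, $\Theta'$ its Sen operator, which maps to $\Theta$, and $\lambda_0:\g'\to\Qp$ the second projection, so that $\lambda_0(\Theta')=1$. Choose normal uniform subgroups $\Gamma'_n=\exp(p^n\Lambda')$ mapping into $\Gamma_n$. For $U$ open and normal in $I$, let $U_n$ be the preimage of $\Gamma_n'$ in $U$.

We call a linear form $\lambda:\g'\to\Cp$ \emph{negligible} if for every $\epsilon>0$ there is a $U$ with the following property: for all large $n$, some $\alpha\in\Cp$ satisfies
\begin{equation}\label{negligible}
|g\alpha-\alpha-\lambda(\log g)|\le\epsilon p^{-n}\qquad\text{for all }g\in U_n.
\end{equation}

\begin{lemm}\label{tate}
A form $\lambda$ is negligible if and only if $\lambda(\Theta')=0$.
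\end{lemm}

\begin{proof}
The negligible forms make up a closed subgroup stable under $\Qpbar$, hence a $\Cp$-vector space. View an open subgroup of $\Gamma'$ as a group of matrices over $\Qp$. Sen's theory gives an invertible matrix $\beta$ over $\Cp$ such that, for $g$ in an open subgroup of $I$,
$$g(\beta)=\exp(-\log g)\exp\big(\lambda_0(\log g)\Theta'\big)\beta.$$
Expanding to first order, the entries of $\xi\mapsto(\xi-\lambda_0(\xi)\Theta')\beta$ are negligible. They span the hyperplane of forms which kill $\Theta'$. It remains to see that $\lambda_0$ is not negligible.

Let $\breve K=\Cp^I$, let $L_n/\breve K$ be the fixed field of $\Gamma'_n$, and let $L_{n,m}$ be the $m$-th layer of the cyclotomic $\Zp$-extension $L_{n,\infty}/L_n$. The different of a finite Galois extension $L/\breve K$ has valuation $\frac1e\int_{-1}^\infty(1-|\Gal(L/\breve K)^u|^{-1})\,du$. By \cite{Sen72}, for $u\ge ne+C$ the integrand is the same for $L_{n,m}$ as for its intersection with the cyclotomic $\Zp$-extension of $\breve K$. For that intersection, the integral of $|\Gal^u|^{-1}$ over $u\le ne+C$ is $O(p^{-m})$. Comparing with the cyclotomic tower \cite[\S3.1]{Tat67}, the different of $L_{n,m+1}/L_{n,m}$ has valuation at least $1-Cp^{-m}$. Hence $p^{-1}\mathrm{Tr}_{L_{n,m+1}/L_{n,m}}$ lowers $v_p$ by at most $Cp^{-m}$. The normalized trace $\mathrm R_n:\widehat L_{n,\infty}\to L_n$ is therefore bounded independently of $n$.

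Suppose that \eqref{negligible} holds for $\lambda_0$. In what follows, $\epsilon$ gets multiplied by constants that depend neither on $U$ nor on $n$. By Ax's theorem \cite{Ax70}, we may assume that $\alpha$ is fixed by the kernel of $\lambda_0\circ\log$ in $U_n$. Let $H'=\ker(I\to\Gamma')$. By \cite[\S3.2]{Tat67} there is an $x$, algebraic over $\breve K$ and fixed by $H'\cap U$, with $|x|\le p$ and $\sum_\sigma\sigma(x)=1$, where $\sigma$ runs over $H'/(H'\cap U)$. For $n$ large, $U_n$ fixes the $\sigma(x)$ and maps onto $\Gamma'_n$. Then $\alpha'=\sum_\sigma\sigma(x\alpha)$ lies in $\widehat L_{n,\infty}$ and still satisfies \eqref{negligible}. Since $\mathrm R_n(g\alpha'-\alpha')=0$, we get $|\lambda_0|\le C\epsilon$ on $\Lambda'$. This is false for small $\epsilon$.
\end{proof}

\begin{prop}\label{vanishing}
For $0\le j<h$, the form $\lambda(\xi)=\theta\phi^{-j}\cal L(\kappa(\xi))$ vanishes at $\Theta$.
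\end{prop}

\begin{proof}
We show that its pullback to $\g'$ is negligible. Fix $N$. For a given $n$, let $M=h(n+N)+j$, and write $x^*=\theta\phi^{-M}[x]\in\Cp$ for $x\in\Cp^\flat$. By \eqref{sen} there is an $s\in(0,1)$, independent of $n$, such that $v_p(a_\gamma^*)\ge2s$ for $\gamma\in\Gamma_n$. Choose $R\ge p$ so large that $p^{rs/2}\ge r$ for all $r\ge R$ and that, for $n$ large,
\begin{equation}\label{star}
v_p\Big(\big(\overline Y_{<R}(a_\gamma)-\kappa(\log\gamma)\big)^*\Big)\ge1\qquad\text{for }\gamma\in\Gamma_n.
\end{equation}

Let $Y$ be the lift of $\overline Y$ given by corollary \ref{primitive} for a lift $T$ of $\pi$. Modulo $p^R$, the coefficients of $Y_{<R}$ lie in a finite unramified extension $W(k')\{\!\{T'\}\!\}$ of $W(k)\{\!\{T\}\!\}$. We may take its residue field $k'(\!(\pi')\!)$ to be the fixed field of $H_K\cap U'$, with $U'$ open and normal in $\G_K$, and we let $U=I\cap U'$. For $n$ large and $g\in U_n$, the element $g\pi'-\pi'$ is small, and $g\pi$ is the value there of the Taylor series of $\pi$. So if we use the coordinate $T'$ in place of $T$, the two estimates above remain true for $n$ large, with $s$ in place of $2s$. The new $Y_{<R}$ is still defined over the same ring modulo $p^R$. We make this change and drop the primes.

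Choose a polynomial $Y_0$ over $W(k)[\![T]\!][1/T]$, without constant term, congruent to $Y_{<R}$ modulo $p^R$. Let $Z(T)$ be a primitive of $Y_0'(0)$. It is the sum of a multiple of $\log T$ and of a Laurent series converging on the punctured open unit disk. Consider
$$\Psi(a)=\log_0Y_0(a)-\big(Z(T+a)-Z(T)\big).$$
The coefficient of $a^r$ has a pole of order at most $Cr$, and its denominator is a power of $p$ which is at most $r$. For $r<R$ it has no denominator, by corollary \ref{primitive}.

We specialize $T$ to $x=\pi^*$, letting $\phi^{-M}$ act on the coefficients, and $a$ to $gx-x$ for $g\in U_n$. Then $a\equiv(g\pi-\pi)^*$ modulo $p$, so $v_p(a)\ge s$, while $v_p(x)\to0$ as $n\to\infty$. By the choice of $R$, $\Psi(a)\in\O_\Cp$ for $n$ large. With Iwasawa's branch of the logarithm we have $Z(gx)=gZ(x)$, and so
$$gZ(x)-Z(x)\equiv\log_0Y_0(a)\bmod\O_\Cp.$$
For $n$ large, \eqref{star} gives $v_p(Y_0(a)-\kappa(\log g)^*)\ge1/2$. The difference of these two points in $\tilde G_0$ also has $v_p\ge1/2$, so its logarithm is integral. Moreover $\log_0(y^*)\equiv\theta\phi^{-M}\cal L(y)$ modulo $\O_\Cp$ for $y\in\m^\flat$. Hence
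$$gZ(x)-Z(x)\equiv p^{-n-N}\lambda(\log g)\bmod\O_\Cp,$$
and $\alpha=p^{n+N}Z(x)$ satisfies \eqref{negligible} with $\epsilon=p^{-N}$.
\end{proof}

\begin{theo}\label{modification}
The map $\kappa:\g\otimes\O_{\cal X}\to\cal E$ is an isomorphism away from $\infty$. It identifies the completion of $\cal E$ at $\infty$ with $\g\otimes\Bdrp+\Bdrp\cdot t^{-1}\tilde\Theta$, where $\tilde\Theta$ is any lift of $\Theta$.
\end{theo}

\begin{proof}
The image is generated by its sections, so its slopes are nonnegative. If its rank were less than $h$, its degree would be $0$ by stability of $\cal E$. It would then be trivial, with fewer than $h$ independent sections, contradicting lemma \ref{kappa}. So the map is injective, and its cokernel has length $\deg\cal E=1$. By proposition \ref{vanishing}, $\Theta$ maps to zero in the fiber at $\infty$.
\end{proof}

\section{The liftable extensions}\label{sec list}

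In this section, we determine when $\rho(I)$ is commutative. Note that $\G_K$ acts on $\End(\cal E)=D$ through conjugation by $\rho$. Below, $I'$ is the intersection of $I$ with a small open normal subgroup of $\G_K$, and
$$\dd=(\g\otimes\B_e)^{I'}=(\g\otimes\mathrm{Frac}\,\B_e)^{I'}.$$
This is a Lie algebra over $\Qp$ of dimension at most $h$. It is also a vector space over the division algebra $\End_{I'}(\cal E)$.

Suppose that $\dim\dd=h$. Then $\g\otimes\B_e=\dd\otimes\B_e$, so $\g$ is a crystalline representation of $I'$ with all slopes zero. Let $\Omega$ be the algebraic closure of $\breve K$. The Hodge filtration of $\dd_\Omega=\dd\otimes\Omega$ satisfies $\g\otimes\Bdrp=\sum_it^{-i}\Fil^i\otimes\Bdrp$. Being invariant, $\Theta$ lies in $\gr^0$, and we choose a lift $\tilde\Theta\in\Fil^0$. As $\mathrm{ad}\,\tilde\Theta$ acts on $\gr^i$ by $-i$, it is diagonalizable and its eigenspaces split the filtration. By theorem \ref{modification}, the lattice of $\cal E$ corresponds in the same way to the filtration
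\begin{equation}\label{filE}
\Fil^1_{\cal E}=\Fil^1+\Omega\tilde\Theta,\qquad\Fil^i_{\cal E}=\Fil^i\quad(i\ne1).
\end{equation}
Its jumps add up to $\deg\cal E=1$, and $\End_{I'}(\cal E)$ consists of the linear endomorphisms of $\dd$ which preserve it.

\begin{prop}\label{necessary}
If $\rho(I)$ is commutative, then condition (3) of theorem \ref{main} holds.
\end{prop}

\begin{proof}
Let $F\subset D$ be a maximal subfield containing $\rho(I)$, and let $E\subset\Qpbar$ be a Galois extension of $\Qp$ which splits $F$. On $\cal X_E=\cal X\otimes E$, the bundle $\cal E$ is the sum of $I$-stable line bundles $\cal E_\tau$, on which $F$ acts by the embeddings $\tau:F\to E$. They are permuted transitively by $\Gal(E/\Qp)$, so they have the same degree, which is positive. Let $\omega_\tau:\cal E\to\cal E_\tau$ be the projection and $\cal H_\tau$ its kernel.

\emph{Step 1: the generic fiber $\h_\tau$ of $\cal H_\tau$ is a Lie subalgebra.} Away from $\infty$, the bracket of $\g$ followed by $\omega_\tau$ gives a map $\bigwedge^2\cal H_\tau\to\cal E_\tau$. We check that it is regular at a point above $\infty$. By theorem \ref{modification}, the completion of $\cal H_\tau$ has a basis whose vectors, except perhaps one, lie in $\g\otimes\Bdrp$. It is thus enough to show that $\omega_\tau([\tilde\Theta,x])$ is divisible by $t$ when $x\in\g\otimes\Bdrp$ and $\omega_\tau(x)=0$. This holds because the kernel of the map from $\g\otimes\Cp$ to the fiber of $\cal E_\tau$ is stable under an open subgroup of $I$, hence under the Sen operator $\mathrm{ad}\,\Theta$. Now $\bigwedge^2\cal H_\tau$ is a sum of line bundles of degree $2\deg\cal E_\tau>\deg\cal E_\tau$, so the map is zero.

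By Lie's classification \cite{Hof65}, the quotient $\mathfrak q_\tau$ of the generic fiber by the largest ideal contained in $\h_\tau$ is of one of three types. It is one-dimensional, or two-dimensional and nonabelian, or it is $\sltwo$ and $\h_\tau$ maps to a Borel subalgebra. The type does not depend on $\tau$, and $\bigcap\h_\tau=0$. So $\g$ is abelian in the first case and solvable in the second. In the third case the generic fiber is a product of $h/3$ copies of $\sltwo$. As the $h$ hyperplanes $\h_\tau$ are independent, they give three Borel subalgebras in each copy.

\emph{Step 2: $\dim\dd=h$.} If $\g$ is solvable, it has a nonzero $I'$-invariant linear form. The $F$-vector space $(\g^\vee\otimes\B_e)^{I'}$ is then nonzero, hence of dimension $h$ over $\Qp$, and we conclude by duality. In the third case, take two of the $I$-stable Borel subalgebras $\mathfrak b,\mathfrak b'$ of one factor. The element of $\mathfrak b\cap\mathfrak b'$ which acts by $1$ on $[\mathfrak b,\mathfrak b]$ is invariant. So the $F$-vector space $\dd$ is nonzero.

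Thus $\dd$ is an $F$-line and $\End_{I'}(\cal E)=F$. We can now regard $\h_\tau$ and $\mathfrak q_\tau$ as a subalgebra and a quotient of $\dd_\Omega$. The filtration \eqref{filE} is split by the eigenlines of $F$. The jump of the $\tau$-eigenline is the largest $m_\tau$ such that $\Fil_{\cal E}^{m_\tau}\not\subset\h_\tau$, and $\sum m_\tau=1$.

\emph{Step 3: the three cases.} In the first case $\dd=\g$, and $\Fil^1_{\cal E}=\Omega\Theta$ is an eigenline of $F$. We embed $F$ in $\Qpbar$ by its action on this line. Then the logarithm, from an open subgroup of $\Gamma$ to $\g\simeq F$, is $F$-analytic, and (a) holds.

In the second case, $\dd$ acts on the line $\mathfrak n_\tau=[\mathfrak q_\tau,\mathfrak q_\tau]$ by a character $\alpha_\tau:\dd\to E$. Let $k_\tau=-\alpha_\tau(\tilde\Theta)\in\Z$ be the jump of $\mathfrak n_\tau$. Since $I'$ acts trivially on $\g/[\g,\g]$, this quotient equals $\dd/[\dd,\dd]$, and $\alpha_\tau$ is also a weight of the adjoint representation of $\g$. The character $\exp(\alpha_\tau\circ\log)$ of $I'$ is therefore a subquotient of $\g\otimes E$, so it is crystalline of slope zero. Its Hodge-Tate weights add up to $0$, which gives $\sum k_\tau=0$.

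We compare $m_\tau$ with $k_\tau$, using that the image of $\h_\tau$ in $\mathfrak q_\tau$ is a line other than $\mathfrak n_\tau$. If $k_\tau>0$, then $m_\tau=k_\tau$. If $k_\tau=0$, the image of $\tilde\Theta$ in $\mathfrak q_\tau$ is central, hence zero, and $m_\tau=0$. If $k_\tau<0$, then $m_\tau$ is $k_\tau$ when $\tilde\Theta\in\h_\tau$, and $1$ otherwise. So each $m_\tau-k_\tau$ is $0$ or at least $2$. As their sum is $1$, the second case does not occur.

In the third case, consider a factor $\sltwo(\Omega)$ of $\dd_\Omega$ in which $\tilde\Theta$ is nonzero, with eigenvalues $0,\pm r$ and $r\geq1$. Its eigenlines for $F$ are the pairwise intersections of three Borel subalgebras, so none of them is nilpotent. If $r\ge2$, then $\Fil^2_{\cal E}$ would give a nilpotent eigenline. Hence $r=1$, the jumps in this factor are $1,1,-1$, and $\Fil^1_{\cal E}$ gives one of the three Borel subalgebras. As $\sum m_\tau=1$, there is exactly one such factor.

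The factors are permuted transitively by $\Gal(E/\Qp)$, so $\dd$ is a form of $\sltwo$ over a field $F_0$, which we embed in $\Qpbar$ by means of this factor. The Borel subalgebra $\Fil^1_{\cal E}$ has three conjugates over $F_0$. A form of $\sltwo$ split by a cubic extension is split. So $\dd=\sltwo(F_0)$ and $\Fil^1_{\cal E}=\mathfrak b_z$, with $z$ cubic over $F_0$. We embed $F$ in $\Qpbar$ by its action on $\gr^{-1}$; its image is $F_0(z)$. The group $\G_K$ normalizes $F=\End_{I'}(\cal E)$, so an open subgroup commutes with $F$. This subgroup acts trivially on $\dd$, since it preserves three Borel subalgebras in each factor. Hence $\g=\Fil^0(\dd\otimes\B_e)=V_z$, and (b) holds.

In both remaining cases, $I$ commutes with $F$ and preserves the eigenline which defines the embedding $F\subset\Qpbar$. It therefore fixes this embedding, that is, $F\subset K^{\mathrm{unr}}$.
\end{proof}

\begin{prop}\label{sufficient}
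If condition (3) of theorem \ref{main} holds, then $\rho(\G_{KF})$ is contained in a subfield of $D$ of degree $h$.
\end{prop}

\begin{proof}
In case (a), $\dd=\g=F$ and $\Fil^1_{\cal E}=\Omega\Theta$ is the eigenline of the inclusion $F\subset\Qpbar$. In case (b), $\dd=\sltwo(F_0)$ and $\Fil^1_{\cal E}=\mathfrak b_z$. We view $\sltwo(F_0)$ as the space of polynomial vector fields of degree at most $2$. Evaluation at $z$ identifies it with $F$, and $F$ then preserves $\Fil_{\cal E}$ and acts on $\gr^{-1}$ by the inclusion.

In both cases $F\subset\End_{I'}(\cal E)$, with equality because $\dim\dd=h$. So $\G_K$ normalizes $F\subset D$. It preserves the line $\Fil^1_{\cal E}$ in case (a) and the line $\gr^{-1}$ in case (b), so it acts on $F\subset D$ as it does on $F\subset\Qpbar$. Thus $\rho(\G_{KF})$ commutes with the maximal subfield $F$, and lies in it.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
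Reduction modulo $p^{N+1}$ shows that (2) implies (1). Propositions \ref{obstruction} and \ref{necessary} show that (1) implies (3). Since $KF/K$ is unramified, proposition \ref{sufficient} and corollary \ref{CM lifts} show that (3) implies (2).

It remains to realize a given pair $(F_0,z)$. Let $\cal V\subset\cal V'$ be the bundles on $\cal X$ obtained from $\sltwo(F_0)\otimes\B_e$, using the filtration of the introduction for $\cal V$, and the same filtration with $\Fil^1$ replaced by $\mathfrak b_z$ for $\cal V'$. Their degrees are $0$ and $1$. As above, $F_0(z)$ acts on $\cal V'$, so $\cal V'$ becomes a sum of conjugate line bundles on some $\cal X_E$. It is therefore semistable, hence stable. Every subbundle of $\cal V$ then has degree at most $0$. So $\cal V=V_z\otimes\O_{\cal X}$, and $V_z$ is a semisimple Lie algebra of dimension $3[F_0:\Qp]$.

The Lie algebra $\g$ of the image of inertia in $\mathrm{Aut}(V_z)$ is a subspace of $\mathrm{Der}(V_z)=V_z$. The space $\g\otimes\Cp$ contains the Sen operator, which spans the kernel $(\mathfrak b_z/\mathfrak n_z)\otimes\Cp$ of the map $\cal V\to\cal V'$ on fibers at $\infty$. So the saturation of $\g\otimes\O_{\cal X}$ in $\cal V'$ has degree $1$, and $\g=V_z$ by stability. The field cut out by $V_z$ is thus totally ramified over a finite extension $K$ of $F_0(z)$, it is strictly APF by \cite{Sen72}, and it satisfies (b).
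\end{proof}

\section{Lifts of finite height}\label{sec height}

In this section, we prove theorem \ref{finite height}. The sufficiency uses the condensation of \cite{Lub94,LMS02}, as does \cite[\S6]{Poy22} for groups of order prime to $p$.

\begin{prop}
If $K_\infty$ is abelian over a subfield $F$ of $K$ of degree $h$, then the action of $\Gamma$ has a lift of finite height.
\end{prop}

\begin{proof}
By local class field theory, $\Gal(F^{\mathrm{ab}}/K_\infty)$ is topologically generated by a subgroup $W$ of $\O_F^\times$ and an element $\alpha\in F^\times$ of valuation $[k:k_F]$. The group $W$ is finite because $h=[F:\Qp]$. Let $E/F$ be unramified with residue field $k$. The fixed field $L_\infty$ of $\alpha$ is generated by the torsion points of a relative Lubin-Tate group over $\O_E$ \cite{dS85}. The series $[a](Y)$ for $a\in\O_F^\times$, together with $[\alpha](Y)\equiv Y^{|k|}$, lift its field of norms \cite[\S4]{Poy22}.

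Let $T=\prod_{w\in W}[w](Y)$. Then $\O_E[\![Y]\!]^W=\O_E[\![T]\!]$ by \cite{Sam66}, and this ring is stable under $[\alpha]$ and the $[a]$. Since $L_\infty/K_\infty$ is totally ramified with group $W$, the reduction of $T$ is a uniformizer of $X$. This gives the required lift.
\end{proof}

Conversely, suppose given a lift of finite height. We replace $P$ by an iterate and enlarge $E$, so that $E/\Qp$ is Galois with group $\Sigma$ and has a residue field with $d$ elements. By \cite[\S\S3--4]{Ber14}, see also \cite[\S5]{Poy22}, the following hold after a change of variable. The series $P$ and $F_g$ lie in $T\O_E[\![T]\!]$, we have $P'(0)\ne0$, and $\eta(g)=F_g'(0)$ is an injective character of $\Gamma$. There is a lift $u\in W_{\O_E}(\O_{\Cp^\flat})$ of $\pi$ with $\phi_d(u)=P(u)$ and $g(u)=F_g(u)$ for $g\in I$. Lubin's logarithm $L=\lim P^{\circ n}/P'(0)^n$ converges on the open unit disk, and satisfies $L\circ P=P'(0)L$ and $L\circ F_g=\eta(g)L$.

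Let $\B$ be the Fr\'echet ring of \cite{FF18} for $E$ and $\Cp^\flat$, with the valuations
$$v_r\Big(\sum\varpi_E^i[x_i]\Big)=\inf_i\big(iv_p(\varpi_E)+rv(x_i)\big),\qquad r>0,$$
where $v(\pi)=1$. For $x\neq 0$, $v_r(x)$ is a concave function of $r$. If $f=\sum f_iT^i$ converges on the open unit disk, then $f(u)\in\B$. For small $r$, $v_r(f(u))$ is equal to $v_r(f)=\inf(v_p(f_i)+ri)$.

The points $\infty_\tau$ of $\cal X_E$ above $\infty$ are indexed by $\tau\in\Sigma$. Let $t_\tau\in\B^{\phi_d=\varpi_E}$ have divisor $\infty_\tau$. An open subgroup of $I$ acts on $t_\tau$ by $\tau^{-1}\circ\chi_E$, where $\chi_E$ is a Lubin-Tate character of $E$. The element $L(u)$ is nonzero and is an eigenvector of $\phi_d$ and of $I$, so its divisor on $\cal X_E$ is supported on the $\infty_\tau$. Hence
\begin{equation}\label{period}
L(u)=b\prod_\tau t_\tau^{e_\tau},\qquad b\in\breve E^\times,\quad e_\tau\ge0.
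\end{equation}
Let $\Sigma_0$ be the set of $\tau$ with $e_\tau>0$.

\begin{lemm}\label{count}
We have $h\,|\Sigma_0|\le|\Sigma|$.
\end{lemm}

\begin{proof}
Let $\gamma\ne1$ in $\Gamma_0$. By \eqref{sen}, if $r\ge Cp^{-hn}$ then $\gamma^{p^n}-1$ raises $v_r$ by at least $v_p(\varpi_E)$ on functions on the disk. So $\log\gamma=p^{-n}\log(\gamma^{p^n})$ is a derivation $\xi\,\partial_T$, where $\xi$ converges on the disk and $v_r(\xi)\ge-\frac1h\log_p(1/r)-C$ for small $r$. Since $\xi L'=\log\eta(\gamma)\cdot L$, the series $\xi$ is nonzero and vanishes at the zeros of $L$. Therefore $\xi(u)=x\prod_{\tau\in\Sigma_0}t_\tau$ for some nonzero $x\in\B$.

The relation $\phi_d(t_\tau)=\varpi_Et_\tau$ gives $v_r(t_\tau)=-\frac1{|\Sigma|}\log_p(1/r)+O(1)$, so that
$$v_r(x)\ge\Big(\frac{|\Sigma_0|}{|\Sigma|}-\frac1h\Big)\log_p(1/r)-C.$$
A concave function is bounded above near $r=0$, which proves the lemma.
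\end{proof}

The opposite inequality is a case of the uncertainty principle for finite groups \cite{Mes92}. We need the case of equality.

\begin{lemm}\label{equality}
There are a field $F\subset\Qpbar$ of degree $h$, an embedding $F\to E$ and an integer $e_0\geq1$ such that the divisor of $L(u)$ is $e_0$ times the preimage in $\cal X_E$ of the point $\infty_{\mathrm{id}}$ of $\cal X_F$.
\end{lemm}

\begin{proof}
By \eqref{period}, $\log\eta=\sum e_\tau\tau^{-1}(\log\chi_E)$ on an open subgroup of $I$. As $\eta$ is injective, $\sum e_\tau\tau^{-1}$ has rank $h$ on $E$, hence in the regular representation of $\Sigma$. Let $e_0=e_{\tau_0}$ be the largest $e_\tau$, and let $\mu=(\sum e_\tau)^{-1}\sum e_\tau\tau_0\tau^{-1}\in\Q[\Sigma]$. In the regular representation, $\mu$ is a stochastic matrix of rank $h$. Its complex eigenvalues have modulus at most $1$, so
$$h\ge\mathrm{Tr}\,\mu=\frac{|\Sigma|e_0}{\sum e_\tau}\ge\frac{|\Sigma|}{|\Sigma_0|}.$$
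By lemma \ref{count} these are equalities. Thus $e_\tau=e_0$ on $\Sigma_0$, and $\mu$ has the eigenvalue $1$ with multiplicity $h$. As $\mu$ has rank $h$ and bounded powers, it is idempotent. Its support is therefore a subgroup $\Sigma_1$ of index $h$, and $\Sigma_0=\Sigma_1\tau_0$. We take $F=E^{\Sigma_1}$, embedded in $E$ by $\tau_0^{-1}$.
\end{proof}

\begin{proof}[End of the proof of theorem \ref{finite height}]
By lemma \ref{equality}, $L(u)$ is the product of an element of $\breve E^\times$ and of the $e_0$-th power of a Lubin-Tate period of $F$. Let $g\in\Gal(\Qpbar/F^{\mathrm{ab}})$. It acts $\breve E$-linearly on $\B$ and fixes $L(u)$. So $u'=g(u)$ satisfies $\phi_d(u')=P(u')$ and $L(u')=L(u)$. For a fixed $r$, the elements $\phi_d^n(u)=P^{\circ n}(u)$ and $\phi_d^n(u')$ tend to $0$ for $v_r$. They have the same image under $L$, which is injective near $0$, so they are equal for large $n$. Hence $u'=u$.

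Thus $g$ fixes $X$, and with it the completed perfection of $X$, which is the tilt of $\widehat K_\infty$ \cite[\S4.3]{Win83}. It follows that $K_\infty\subset F^{\mathrm{ab}}$. As $[F:\Qp]=h$, the Lubin-Tate character identifies $\g$ with $F$, and $\Theta$ with the idempotent of $F\otimes\Cp$ given by the inclusion $F\subset\Cp$. Since $\Gamma$ is abelian, $\G_K$ acts trivially on $\g$. The invariance of $\Theta$ then shows that $F\subset K$.
\end{proof}

\begin{coro}\label{base change}
Let $K_\infty/K$ have a lift of finite height, let $F$ be as in theorem \ref{finite height}, and let $K'/K$ be a finite extension such that $K'K_\infty/K'$ is totally ramified. Then $K'K_\infty/K'$ has a lift of finite height if and only if $K'/F$ is abelian.
\end{coro}

\begin{proof}
The field $F$ is the field of definition of the line $\Cp\Theta\subset\g\otimes\Cp$, and this line is the same for both extensions. The claim follows from theorem \ref{finite height}.
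\end{proof}

\end{document}
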